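\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ddr}{\mathrm{d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{A characterization of the posterior convergence rates of nonparametric location-scale mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dirichlet process mixtures of normals are usually fitted with a separate covariance matrix for each component, on the grounds that this lets them follow the local geometry of the data. We determine exactly what this flexibility achieves. For the standard hierarchical priors, and for every density satisfying two weak integrability conditions, we show that the posterior contracts in Hellinger distance at rate $n^{-s/(2s+1)}$ if and only if the density can be approximated at rate $N^{-s}$ by sums of $N$ positive polynomials on simplices of arbitrary shape, both statements being up to logarithmic factors. The key fact is that such a polynomial piece is reproduced, with nonnegative weights, by polylogarithmically many normal densities. It follows that one fixed prior is nearly minimax for log-concave densities and their heavy-tailed analogues in every dimension, for densities with jumps along curved boundaries, and for Barron classes, where the exponent of the rate exceeds $1/4$ whatever the dimension. Mixtures with a common covariance matrix provably fail already on the uniform density of a cube.
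\end{abstract}

\noindent\textbf{Keywords:} Bayesian nonparametrics; density estimation; Dirichlet mixture; log-concavity; maxiset; nonlinear approximation; posterior asymptotics

\section{Introduction}

A Dirichlet process (DP) mixture of normals \citep{Fer73,Lo84} models a density on $\R^d$ as
\begin{equation}\label{eq:model}
 f(x)=\int\phi_{\theta}(x)\,\ddr P(\theta),\qquad P\sim DP(\alpha P^*),
\end{equation}
where $\phi_\theta$ is the normal density with mean and covariance $\theta=(\mu,\Sigma)$. Following \citet{EW95} and \citet{MEW96}, one normally mixes over both $\mu$ and $\Sigma$ and puts hyperpriors on the parameters of $P^*$. The hope is that small or elongated components will settle where the density has fine structure, and large ones elsewhere.

Asymptotic theory has given this hope little support. Location mixtures, whose components share one covariance matrix, attain the minimax rate $n^{-\beta/(2\beta+d)}$ up to logarithms for $\beta$-H\"older densities with light tails \citep{KRV10,STG13}. For location-scale mixtures \citet{CDB17} proved consistency, but obtained only the rate $n^{-\beta/(2\beta+d+\kappa)}$, with $\kappa=2$ for an inverse-Wishart base measure. They suggested that the merit of these mixtures would show on other classes of densities, and observed that a new approximation scheme would be needed to see it. \citet{NR17} found a similar gap in regression and introduced hybrid priors to close it. \citet{BRR24} designed location-scale priors that adapt to H\"older densities near a manifold. All these results give sufficient conditions of H\"older type. They do not say which densities a location-scale mixture learns at a given rate.

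In this paper we answer that question, up to logarithmic factors, for a class of priors that includes the one of \citet{MEW96}. The posterior performs as well as the best sum of positive polynomials on simplices, where the number, sizes, shapes and orientations of the simplices are chosen with knowledge of the true density. Moreover, its polynomial rate of contraction is never better than this. In the language of \citet{KP00}, we identify the maxiset of the posterior. On the line the criterion is Besov smoothness of the square root of the density. In higher dimension it gives nearly minimax rates on several classes for which the prior was not designed. For instance, the posterior attains the optimal rate for log-concave densities in every dimension without being told about log-concavity.

The main step is an approximation theorem. Gaussian sums with coefficients of either sign are known to match wavelets \citep{HR10} and, in the plane, curvelets \citep{EHR19}. Those constructions rely on cancellation and do not produce mixtures. On the line, \citet{LLM22} approximate the indicator of an interval by polylogarithmically many Gaussian bumps, and \citet{CDSS14} approximate Gaussians by piecewise polynomials. We show that, in any dimension, nonnegative Gaussian sums and positive polynomials on simplices simulate each other at polylogarithmic cost. The statistical step uses the scheme of \citet{GGV00} and the stick-breaking sieve of \citet{STG13}, with a Vapnik--Chervonenkis (VC) bound in place of metric entropy, so that no upper bound on the tails of $P^*$ is required. VC arguments have given Hellinger oracle inequalities for non-Bayesian estimators of mixtures in \citet{Lec23} and \citet{CL26}.

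Section~\ref{sec:main} contains the general results. Section~\ref{sec:ill} verifies their assumptions for common priors. Section~\ref{sec:rates} derives rates for specific classes of densities, and Section~\ref{sec:disc} discusses the limits of the results. Proofs not given in the text are in the Appendix.

\section{Posterior contraction}\label{sec:main}

The dimension $d$ is fixed. For nonnegative integrable $f,g$ let $h(f,g)=\|\sqrt f-\sqrt g\|_2$. Recall that $h^2(f,g)\le\|f-g\|_1$ and $h^2(\sum f_i,\sum g_i)\le\sum h^2(f_i,g_i)$. The eigenvalues of $\Sigma$ are $\lambda_1(\Sigma)\ge\dots\ge\lambda_d(\Sigma)$. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d$, the prior and the parameters of the class of densities under consideration. We write $u_n\lessapprox v_n$ if $u_n\le Cv_n(\log n)^C$ for all large $n$.

Let $\xi$ be a hyperparameter, random or fixed, which determines $\alpha$ and $P^*=P^*_\xi$. Given $\xi$, model \eqref{eq:model} reads
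\begin{equation}\label{eq:stick}
 f=\sum_{j\ge1}\pi_j\phi_{\theta_j},\qquad \pi_j=V_j\prod_{i<j}(1-V_i),
\end{equation}
with independent $\theta_j\sim P^*_\xi$ and $V_j\sim\mathrm{beta}(1,\alpha)$. We denote the resulting prior by $\Pi$. For $T\ge1$ put
\begin{align*}
 \Theta_T&=\{(\mu,\Sigma):\ \|\mu\|\le T,\ T^{-1}\le\lambda_d(\Sigma)\le\lambda_1(\Sigma)\le T\},\\
 B_T(\mu,\Sigma)&=\{(\mu',\Sigma'):\ \|\mu'-\mu\|\le T^{-1},\ \|\Sigma'^{-1}-\Sigma^{-1}\|_2\le T^{-1}\}.
\end{align*}
Throughout Sections~\ref{sec:main} and \ref{sec:rates} we assume the following, for some $c_1,c_2>0$.
\begin{itemize}
\item[(P1)] $\E e^{c_1\alpha}<\infty$.
\item[(P2)] For every large $T$ there is a set $\Xi_T$ of prior probability at least $e^{-c_2\log^2T}$ such that, for all $\xi\in\Xi_T$ and $\theta\in\Theta_T$,
$$c_2^{-1}\le\alpha\le c_2,\qquad P^*_\xi(B_T(\theta))\ge e^{-c_2\log^2T}.$$
\end{itemize}

The data $X_1,\dots,X_n$ are i.i.d.\ with density $f_0$ and law $F_0$. We write $\E_0$ for their expectation and $\Pi_n$ for the posterior. Fix $a>0$, as small as desired, and let
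$$\F_n=\Big\{f_0:\ \int\big(\|x\|^a+f_0(x)^a\big)f_0(x)\,\ddr x\le n\Big\}.$$
Any density for which this integral is finite belongs to $\F_n$ for large $n$. It may be discontinuous, unbounded or heavy tailed, and it may vanish anywhere.

Let $\G_N$ be the set of linear combinations, with nonnegative coefficients, of at most $N$ normal densities with arbitrary parameters. Define
$$\delta_N(f_0)=\inf_{g\in\G_N}h(f_0,g),\qquad r_n^2=r_n^2(f_0)=\inf_{N\ge1}\Big\{\delta_N^2(f_0)+\frac Nn\Big\}.$$
Note that $1/n\le r_n^2\le2$. Two lemmas relate the posterior to these quantities.

\begin{lemma}\label{lem:denom}
For large $n$ and all $f_0\in\F_n$, with probability at least $1-2/n$,
$$\int\prod_{i\le n}\frac{f}{f_0}(X_i)\,\ddr\Pi(f)\ge\exp(-Cnr_n^2\log^2n).$$
\end{lemma}

Let $\mathcal S_H$ be the set of densities $f$ such that $g\le f$ and $\int(f-g)\le1/n$ for some $g\in\G_H$.

\begin{lemma}\label{lem:test}
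For $n\ge16$, $1\le H\le n$ and any density $f_0$, there is a test $\psi$ such that $\E_0\psi\le1/n$ and $\E_f(1-\psi)\le8e^{-H}$ for all $f\in\mathcal S_H$ with $h(f,f_0)>C\sqrt{H/n}\,\log n$.
\end{lemma}

\begin{theorem}\label{th:oracle}
There is a constant $M$ such that, for large $n$ and all $f_0\in\F_n$,
$$\E_0\Pi_n\Big(\delta_{H_n}(f_0)-n^{-1/2}\le h(f,f_0)\le Mr_n(\log n)^{5/2}\Big)\ge1-\frac Mn,$$
where $H_n=\lceil Mnr_n^2\log^3n\rceil$.
\end{theorem}

\begin{proof}
Let $\Lambda=Cnr_n^2\log^2n$ be the exponent in Lemma~\ref{lem:denom}. For any set $U$ and test $\psi$, that lemma and Fubini's theorem give
\begin{equation}\label{eq:basic}
 \E_0\Pi_n(U)\le\frac2n+\E_0\psi+e^{\Lambda}\int_U\E_f(1-\psi)\,\ddr\Pi(f).
\end{equation}
Given $\alpha$, the variable $-\log\sum_{j>H}\pi_j$ is a sum of $H$ independent exponentials of rate $\alpha$. By Chernoff's bound and (P1),
$$\Pi\Big(\sum_{j>H}\pi_j>\frac1n\Big)=\Pr\{\mathrm{Poisson}(\alpha\log n)\ge H\}\le\E e^{c_1\alpha}\Big(1+\frac{c_1}{\log n}\Big)^{-H}.$$
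Take $H=\lceil M_1nr_n^2\log^3n\rceil$ with $M_1$ so large that both this probability and $8e^{-H}$ are at most $e^{-\Lambda}/n$. By \eqref{eq:basic} with $\psi=0$, the expected posterior mass outside $\mathcal S_H$ is at most $3/n$. Every $f\in\mathcal S_H$ is within $n^{-1/2}$ of $\G_H$, which gives the lower bound for any $M\ge M_1$. If $H\le n$, the upper bound follows from \eqref{eq:basic} with the test of Lemma~\ref{lem:test}. If $H>n$, it is trivial because $h\le\sqrt2$.
\end{proof}

By convexity of $h^2$, the posterior mean has squared Hellinger risk at most $Cr_n^2\log^5n$. The real problem is therefore to understand $\delta_N(f_0)$.

Call a \emph{cell} of degree $k$ a function $p\one_S$, where $S\subset\R^d$ is a $d$-dimensional simplex and $p$ is a polynomial of degree at most $k$ with
$$0<\max_Sp\le2\min_Sp.$$
Let $\PP_{N,k}$ be the set of sums of at most $N$ cells of degree $k$, and put
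$$e_{N,k}(f_0)=\inf_{g\in\PP_{N,k}}h(f_0,g).$$
The simplices may overlap and may be arbitrarily thin. Functions are identified up to null sets. We use freely that a polytope with boundedly many facets can be cut into boundedly many simplices. Thus histograms on such polytopes are sums of cells, and piecewise log-polynomial densities nearly are (Lemma~\ref{lem:exp} in the Appendix).

\begin{theorem}\label{th:approx}
Let $0<\epsilon\le e^{-2}$. The constants below depend only on $d$.
\begin{itemize}
\item[(i)] For every $g\in\PP_{N,k}$, $k\ge1$, there is $g'\in\G_{N'}$ with $\|g-g'\|_1\le\epsilon\|g\|_1$ and
$$N'\le CNk^{2d}\{\log(k/\epsilon)\}^{4d+5/2}.$$
\item[(ii)] For every $g\in\G_N$ there is $g'\in\PP_{N',k}$ with $\|g-g'\|_1\le\epsilon\|g\|_1$, $N'\le CNL^d$ and $k\le CL/\log L$, where $L=\log(1/\epsilon)$.
\end{itemize}
\end{theorem}

Part (i) exploits the fact that Gaussian functions are closed under products. A cell is the product of a polynomial and of the indicators of $d+1$ half-spaces, and each of these factors can be approximated separately with nonnegative weights. The components of the product become thin near the faces of the simplex, which is where mixing over full covariance matrices is used. We can now prove the main result.

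\begin{theorem}\label{th:main}
\emph{(a)} For large $n$ and all $f_0\in\F_n$,
$$\E_0\Pi_n\Big(h(f,f_0)>C(\log n)^{2d+4}\inf_{N\ge1,\ 1\le k\le n}\Big\{e_{N,k}(f_0)+k^d\sqrt{N/n}\Big\}\Big)\le\frac Mn.$$
\emph{(b)} Let $f_0$ be a density with $\int(\|x\|^a+f_0^a)f_0<\infty$, let $s>0$ and put $\gamma=s/(2s+1)$. The following statements are equivalent.
\begin{itemize}
\item[(i)] For some $c$, $\Pi_n\{h(f,f_0)>n^{-\gamma}(\log n)^c\}\to0$ in probability.
\item[(ii)] $\delta_N(f_0)\lessapprox N^{-s}$.
\item[(iii)] $e_{N,\lceil\log N\rceil}(f_0)\lessapprox N^{-s}$.
\end{itemize}
\end{theorem}

\begin{proof}
Any $g$ with $h(f_0,g)\le2$ has $\|g\|_1\le9$. Hence Theorem~\ref{th:approx}(i) with $\epsilon=1/n$ gives
$$r_n\le C\{e_{N,k}(f_0)+k^d(\log n)^{2d+5/4}\sqrt{N/n}\},$$
and (a) follows from Theorem~\ref{th:oracle}.

In (b), the equivalence of (ii) and (iii) follows from the two parts of Theorem~\ref{th:approx} with $\epsilon=N^{-2s}$ and the monotonicity of $\delta_N$ and $e_{N,k}$. The degree produced by part (ii) is $O(\log N/\log\log N)$, so it is eventually below $\log N$. If (ii) holds, the choice $N=\lceil n^{1/(2s+1)}\rceil$ gives $r_n\lessapprox n^{-\gamma}$, and (i) follows from Theorem~\ref{th:oracle}.

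Assume (i), with $c\ge0$. For large $n$, the event $\{h(f,f_0)\le n^{-\gamma}(\log n)^c\}$ and the event in Theorem~\ref{th:oracle} both have expected posterior mass above $1/2$, so they intersect. Therefore $\delta_{H_n}(f_0)\le2n^{-\gamma}(\log n)^c$. This does not yet give (ii), because $H_n$ depends on $r_n$, so we compare two sample sizes. Let $b=4/(1-2\gamma)$ and $c'=2c+2\gamma b$. For large $m$ take $n=\lceil m/(\log m)^b\rceil$. Then
$$r_m^2\le\delta_{H_n}^2(f_0)+\frac{H_n}m\le Cm^{-2\gamma}(\log m)^{c'}+C\,\frac nm\,r_n^2\log^3m.$$
In terms of $u_m=m^{2\gamma}r_m^2/(\log m)^{c'}$ this gives
$$u_m\le C+C(n/m)^{1-2\gamma}(\log m)^3\,u_n\le C+Cu_n/\log m.$$
Since $n<m$ and $C/\log m\le1/2$ for large $m$, the sequence $(u_m)$ is bounded by induction. Thus $r_m\lessapprox m^{-\gamma}$. By the definition of $r_m$, there are $N_m\lessapprox m^{1-2\gamma}$ with $\delta_{N_m}(f_0)\lessapprox m^{-\gamma}$. As $\delta_N$ is nonincreasing and $\gamma/(1-2\gamma)=s$, (ii) follows.
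\end{proof}

\section{Illustration}\label{sec:ill}

Condition (P2) says that no location, scale or shape of polynomial size is very unlikely. It holds without any hyperprior if $(\mu,\Sigma^{-1})$ has a density under $P^*$ that is bounded below by a power of $1/T$ on $\Theta_T$. It fails for an inverse-Wishart distribution with a fixed scale matrix, which gives exponentially small mass to small eigenvalues. The hyperpriors used in practice remove this obstacle, because the hyperparameter has to become extreme only once for all the components.

\begin{corollary}\label{cor:priors}
Let $\alpha$ be fixed or gamma distributed, and let all hyperparameters be independent with fixed nondegenerate hyperpriors. Then (P1) and (P2), and hence Theorems~\ref{th:oracle} and \ref{th:main}, hold for each of the following choices of $P^*_\xi$.
\begin{itemize}
\item[(i)] $\mu\sim N(m,B)$ and, independently, $\Sigma\sim IW(\Psi,\nu)$ with $\nu>d-1$ fixed. Here $m$ is normal, $B$ is inverse-Wishart and $\Psi$ is Wishart.
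\item[(ii)] $\Sigma$ and $m$ are as in (i), and $\mu\mid\Sigma\sim N(m,\Sigma/\kappa)$ with $\kappa$ gamma distributed.
\item[(iii)] $\mu$ is as in (i), and $\Sigma=O\Omega O^T$. Here $O$ is uniform on the orthogonal group and $\Omega^{-1}$ is diagonal with i.i.d.\ gamma entries, whose rate $b$ is gamma distributed.
\item[(iv)] $\mu$ is as in (i), and $\Sigma=\Gamma\Gamma^T+\Omega$ with $\Omega$ as in (iii). Here $\Gamma$ is a $d\times(d-1)$ matrix of i.i.d.\ $N(0,\tau^2)$ entries and $\tau^2$ is inverse gamma.
\end{itemize}
\end{corollary}

Case (i) is the specification of \citet{MEW96}, and (ii) is the usual conjugate one. Cases (iii) and (iv) are hierarchical versions of the spectral and factor priors considered by \citet{CDB17}. The densities in Proposition~2 of that paper satisfy $\delta_N(f_0)\lessapprox N^{-\beta/d}$, by the finite mixture constructed in its proof following \citet{STG13}. So for these priors the rate $n^{-\beta/(2\beta+d+\kappa)}$ improves to $n^{-\beta/(2\beta+d)}$ up to logarithms.

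\section{Posterior convergence rates}\label{sec:rates}

We say that the posterior \emph{attains the rate} $\epsilon_n$ on a class of densities if, for some $C$ and all large $n$,
$$\E_0\Pi_n\{h(f,f_0)>\epsilon_n(\log n)^C\}\le M/n$$
for every $f_0\in\F_n$ in the class. The prior is the same in all the statements below.

On the line, the criterion of Theorem~\ref{th:main} takes a classical form. Let $\sigma_{N,k}(u)$ be the $L_2$ distance from $u$ to the functions that are polynomials of degree at most $k$ on each of $N$ disjoint bounded intervals and vanish elsewhere.

\begin{proposition}\label{pr:line}
Let $d=1$ and fix an integer $k\ge1$ with $k+1\ge s$. The statements in Theorem~\ref{th:main}(b) are equivalent to $\sigma_{N,k}(\sqrt{f_0})\lessapprox N^{-s}$.
\end{proposition}

On a bounded interval, for $0<s<k+1$ and $1/\tau=s+1/2$, a function $u$ belongs to the Besov space $B^s_{\tau,\tau}$ if and only if $\sum_NN^{-1}\{N^s\sigma_{N,k}(u)\}^\tau<\infty$ \citep[Petrushev's theorem; see][Chapter 12]{DL93}. Hence, for a compactly supported $f_0$ as in Theorem~\ref{th:main}(b), the supremum of the attainable exponents $\gamma<1/2$ is exactly $s^*/(2s^*+1)$, where
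$$s^*=\sup\{s:\ \sqrt{f_0}\in B^s_{\tau,\tau},\ 1/\tau=s+1/2\}.$$

We turn to shape constraints. Fix $\nu>d$ and let $\mathcal C_\nu$ consist of all log-concave densities and all densities of the form $V^{-\nu}$ with $V:\R^d\to(0,\infty]$ convex. It contains the uniform densities on convex bodies, as well as densities with polynomial tails such as the Cauchy density (for $\nu=d+1$).

\begin{proposition}\label{pr:concave}
On the class of mixtures of $J$ members of $\mathcal C_\nu$, the posterior attains the rate $(J/n)^{2/5}$ if $d=1$, and the rate $(J/n)^{1/(d+1)}$ if $d\ge2$. The constants do not depend on $J$.
\end{proposition}

For fixed $J$ these rates are minimax, already over bounded log-concave densities with bounded support \citep{KS16}. For $J=1$, shape-constrained maximum likelihood attains them up to logarithms \citep{KS16,KDR19,Han21}. \citet{MRS20} obtained the univariate rate with a prior supported on log-concave densities. Here no shape information is used, and neither $J$ nor $\nu$ needs to be known.

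Next we consider jumps. Let $d\ge2$, $\beta>0$, $\kappa\in[1,2]$ and $B>0$. Call $\Omega\subset[0,1]^d$ \emph{regular} if, for each dyadic $r$, its relative boundary meets at most $Br^{1-d}$ dyadic cubes of side $r$, and in each of them $\Omega$ differs from a half-space by a set of volume at most $Br^{d-1+\kappa}$. Domains with a $C^\kappa$ boundary are regular for large $B$.

\begin{proposition}\label{pr:jump}
Consider the densities $e^{u_1}\one_\Omega$ and $e^{u_1}\one_\Omega+e^{u_2}\one_{[0,1]^d\setminus\Omega}$, where $\Omega$ is regular and $u_1,u_2$ have $\beta$-H\"older norm at most $B$ on $[0,1]^d$. On this class the posterior attains the rate
$$n^{-\beta/(2\beta+d)}+n^{-\kappa/\{2(\kappa+d-1)\}}.$$
\end{proposition}

The two terms are the minimax rates for the smooth part and for the support, respectively \citep{KT93}.

The third class comes from neural networks. Let $\mathcal N_B$ be the set of densities on $[0,1]^d$ with $f_0\ge1/B$ and
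$$f_0(x)=\int(w^Tx+b)_+\,\ddr\rho(w,b),$$
where $\rho$ is a signed measure on $\{\|w\|=1,\ |b|\le2\sqrt d\}$ of total variation at most $B$.

\begin{proposition}\label{pr:barron}
For $d\ge2$, the posterior attains the rate $n^{-(d+3)/(4d+6)}$ on $\mathcal N_B$.
\end{proposition}

The exponent exceeds $1/4$ for every $d$. For large $B$ it is minimax, because the $L_2$ entropy of the class is of order $\epsilon^{-2d/(d+3)}$ \citep{SX24}, so that the results of \citet{YB99} apply.

We close with two lower bounds. The first uses the converse half of the theory and shows that boundary smoothness beyond order two need not help. The second separates location-scale mixtures from location mixtures.

\begin{proposition}\label{pr:lower}
Let $d\ge2$.
\begin{itemize}
\item[(i)] If $f_0$ is uniform on the unit ball, then for some $C$ the posterior probability of
$$n^{-1/(d+1)}(\log n)^{-C}\le h(f,f_0)\le n^{-1/(d+1)}(\log n)^{C}$$
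tends to one in probability.
\item[(ii)] If $f_0$ is uniform on $[0,1]^d$, the posterior attains the rate $n^{-1/2}$. In contrast, for any DP location mixture with fixed $\alpha$, any base measure and any prior on the common covariance matrix, the posterior probability of $h(f,f_0)\le cn^{-1/(2d)}(\log n)^{-1/4}$ tends to zero.
\end{itemize}
\end{proposition}

Since $2d>d+1$, no such location mixture is nearly minimax for log-concave densities when $d\ge2$.

\section{Discussion}\label{sec:disc}

For the usual hierarchical priors, finding the polynomial contraction rate of a DP location-scale mixture at a given density is equivalent to a deterministic problem of approximation by polynomials on simplices. Upper and lower bounds for that problem translate into bounds for the posterior, with no further analysis of the prior.

The results have definite limits. We have not tried to optimize the powers of $\log n$. These powers and the constants grow with $d$, so Proposition~\ref{pr:barron} concerns the exponent of $n$ and does not cover growing dimension. The characterization is specific to the Hellinger distance, although its upper bounds carry over to $L_1$. Base measures that violate (P2), such as the inverse-Wishart distribution with fixed scale, are not covered. Finally, the proof of Theorem~\ref{th:oracle} uses the geometric decay of the weights in \eqref{eq:stick}, and does not apply as it stands to Gibbs-type priors with polynomially decaying weights.

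\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:denom}]
Choose $N$ and $g\in\G_N$ with $h^2(f_0,g)+N/n\le2r_n^2$. Then $N\le4n$ and $\|g\|_1\le9$. Let $\rho=n^{3/a}$ and $D=\{x:\|x\|\le\rho,\ 0<f_0(x)\le\rho\}$. Markov's inequality gives $F_0(D^c)\le n^{-2}$. Let $T=n^A$, with $A$ large depending on $d$ and $a$.

\emph{Step 1: removing extreme components.} A normal density with $\lambda_1(\Sigma)>T$ gives $D$ mass at most $\rho/\sqrt T$. One with $\lambda_1(\Sigma)\le T$ and $\|\mu\|>T$ gives $D$ mass at most $4d/T$, by Chebyshev's inequality. One with $\lambda_d(\Sigma)<1/T$ has mass at most $T^{-1/2}$ outside a slab of width $2T^{-1/4}$, and the intersection of this slab with $D$ has $F_0$-measure at most $(2\rho)^dT^{-1/4}$.

Let $W$ be the union of $D^c$ and the slabs arising from the components of $g$. Let $g'$ be obtained from $g$ by deleting the components whose parameters lie outside $\Theta_T$. For large $A$ we have $F_0(W)\le1/n$ and $\int_{W^c}(g-g')\le9/n$. Since $0\le g'\le g$,
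$$|\sqrt{f_0}-\sqrt{g'}|\le|\sqrt{f_0}-\sqrt g|+\sqrt{f_0}\,\one_W+\sqrt{g-g'}\,\one_{W^c},$$
so $h(f_0,g')\le Cr_n$. Let $\tilde g$ be $g'+n^{-1}\phi_{(0,TI)}$ divided by its integral. Normalization at most doubles the distance to a probability density. Thus $\tilde g=\sum_{j\le J}w_j\phi_{\theta_j^0}$ is a density with
$$J\le N+1,\qquad\theta_j^0\in\Theta_T,\qquad h(f_0,\tilde g)\le Cr_n,\qquad R:=\tilde g/f_0\ge n^{-C}\ \text{on }D.$$

\emph{Step 2: the likelihood of $\tilde g$.} Let $\lambda=1/\log n$. For $R\ge n^{-C}$,
$$R^{-\lambda}\le1+\lambda(1-R)+C'(\sqrt R-1)^2.$$
Indeed, this follows from Taylor's formula on $[1/4,4]$, from $R\le4(\sqrt R-1)^2$ for $R\ge4$, and from $R^{-\lambda}\le e^C$ for $R\le1/4$. Also
$$\int_D(f_0-\tilde g)\le\int_{D^c}\tilde g\le2h^2(f_0,\tilde g)+2F_0(D^c).$$
Hence $\int_DR^{-\lambda}f_0\le1+Cr_n^2$. By Markov's inequality, the probability that all $X_i$ lie in $D$ and $\prod_iR(X_i)<e^{-t}$ is at most $\exp(-\lambda t+Cnr_n^2)$. Taking $t=Cnr_n^2\log n+\log^2n$ shows that, with probability at least $1-2/n$, all $X_i$ lie in $D$ and $\prod_iR(X_i)\ge\exp(-Cnr_n^2\log^2n)$.

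\emph{Step 3: prior mass.} Let $w_j'=(1-1/n)w_j$ and $v_j=w_j'/(1-\sum_{i<j}w_i')$, so that $1-v_j\ge1/n$. Consider the event
$$\xi\in\Xi_{T^4},\qquad\theta_j\in B_{T^4}(\theta_j^0),\qquad v_j\le V_j\le v_j+n^{-4}\qquad(j\le J).$$
By (P2) and the form of the beta density, it has prior probability at least $\exp(-CJ\log^2n)$, and $J\le4nr_n^2$. On this event $\pi_j\ge w_j'(1-n^{-3})^J\ge(1-1/n)^2w_j$. Comparing determinants and quadratic forms also gives $|\log\phi_{\theta_j}-\log\phi_{\theta_j^0}|\le CT^{-2}\le1/n$ on $D$. Thus $f\ge(1-1/n)^3\tilde g$ on $D$, and the lemma follows from Step 2.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
We use the VC inequalities for relative deviations \citep[see][Section 5.1]{BBL05}. If a class $\mathcal A$ picks out at most $S$ subsets from any $2n$ points, and $\mathbb F_n$ is the empirical measure of a sample from $F$, they imply
\begin{equation}\label{eq:VC}
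 \Pr\Big\{\sup_{A\in\mathcal A}\big|\sqrt{\mathbb F_n(A)}-\sqrt{F(A)}\big|>\epsilon\Big\}\le8Se^{-n\epsilon^2/4}.
\end{equation}
The class below is indexed measurably by a Euclidean parameter, so the supremum is universally measurable. Detecting the Hellinger distance through a single set, at the cost of a logarithm, is a known device; see \citet{CL26} and the references there.

For $g=\sum_{j\le H}w_j\phi_{\theta_j}$ with all $w_j>0$, let $R=g/f_0$, with $R=\infty$ where $f_0=0$. Let $y_j$ be $\min(w_j\phi_{\theta_j}/f_0,4)$ rounded down to a multiple of $1/(nH)$, and put $\tilde R=\min(\sum_jy_j,4)$. Then
$$\tilde R\le\min(R,4)\le\tilde R+1/n.$$
Let $J=\lceil\frac12\log_2n\rceil$. The class $\mathcal A$ consists, for all such $g$, of the $2J+1$ sets
$$\{\tilde R>2\},\qquad\{t<\tilde R-1\le2t\},\qquad\{t<1-\tilde R\le2t\}\qquad(t=2^{-1},\dots,2^{-J}).$$

The values of $y_j$ at $2n$ given points are determined by comparing the quadratic polynomial $\log(w_j\phi_{\theta_j})$ with at most $4nH$ fixed thresholds at each point. These polynomials lie in a vector space of dimension $q=(d+1)(d+2)/2$, so their subgraphs form a class of VC dimension at most $q$. By Sauer's lemma there are at most $(8n^2H+1)^q$ possible outcomes for each $j$. Hence $\log S\le CH\log n$.

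Let $G$ be the measure with density $g$. Each of the $2J+1$ sets $A$ attached to $g$ satisfies
\begin{equation}\label{eq:band}
 \int_A(\sqrt g-\sqrt{f_0})^2\le324\big(\sqrt{G(A)}-\sqrt{F_0(A)}\big)^2.
\end{equation}
On $\{\tilde R>2\}$ we have $g>2f_0$. The left side is then at most $G(A)$, and the square on the right is at least $G(A)/12$. On a set of level $t$ we have $1/n\le t/2$, so $R<4$, the sign of $R-1$ is constant, and $t/2\le|R-1|\le3t$. The left side is then at most $9t^2F_0(A)$, and the square on the right is at least $t^2F_0(A)/36$. This proves \eqref{eq:band}. Outside all these sets, $|R-1|\le2n^{-1/2}$.

Now let $f\in\mathcal S_H$ have law $F$, and take $g$ as in the definition of $\mathcal S_H$, splitting components if needed to have exactly $H$. Both $h(f,g)$ and $|\sqrt{F(A)}-\sqrt{G(A)}|$ are at most $n^{-1/2}$. Summing \eqref{eq:band}, we get
$$h(f,f_0)\le C\sqrt{\log n}\,\Big\{\sup_{A\in\mathcal A}\big|\sqrt{F(A)}-\sqrt{F_0(A)}\big|+n^{-1/2}\Big\}.$$
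Let $n\epsilon^2=C_1H\log n$ with $C_1$ large, and let $\psi$ reject when $\sup_A|\sqrt{\mathbb F_n(A)}-\sqrt{F_0(A)}|>\epsilon$. By \eqref{eq:VC}, $\E_0\psi\le1/n$. If $h(f,f_0)>C\epsilon\sqrt{\log n}$ with $C$ large, some $A$ has $|\sqrt{F(A)}-\sqrt{F_0(A)}|>2\epsilon$. Applying \eqref{eq:VC} to this one set gives $\E_f(1-\psi)\le8e^{-n\epsilon^2/4}\le8e^{-H}$.
\end{proof}

The next lemma is the moment matching argument of \citet{GV01}.

\begin{lemma}\label{lem:moment}
Let $\rho$ be a finite measure on a cube $y_0+[-r,r]^p$. Suppose that, for every $x$, the function $K(x,\cdot)$ is holomorphic near the closed polydisc with center $y_0$ and radius $2r$, and is bounded by $B$ on it. For each integer $J\ge1$ there is a measure $\rho'$ on the cube, with the same mass and at most $J^p$ atoms, such that
$$\sup_x\Big|\int K(x,y)\,\ddr(\rho-\rho')(y)\Big|\le p\,2^{p+1}B\|\rho\|\,2^{-J}.$$
\end{lemma}

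\begin{proof}
By Carath\'eodory's theorem, some $\rho'$ with at most $J^p$ atoms matches all moments of $\rho$ of degree less than $J$ in each variable. By Cauchy's estimates, the Taylor term of $K(x,\cdot)$ with multi-index $j$ is at most $B2^{-|j|}$ on the cube. The unmatched terms therefore sum to at most $p\,2^pB2^{-J}$.
\end{proof}

We also use Markov's inequality for convex bodies \citep{Wil74}. On the standard simplex $S$ it gives, for every polynomial $u$ of degree at most $k$,
\begin{equation}\label{eq:markov}
 \max_S|\partial_iu|\le m\max_S|u|,\qquad m=C_dk^2\ge1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:approx}(i)]
It suffices to treat one cell $p\one_S$. By affine invariance and scaling we may assume $1\le p\le2$ on $S$ and
$$S=\{\ell_0\ge0,\dots,\ell_d\ge0\},\qquad\ell_i(x)=x_i\ \ (i\ge1),\qquad\ell_0(x)=1-\sum_ix_i.$$
Let $L=\log(k/\epsilon)$. It is enough to reach an $L_1$ error of $C\epsilon$.

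\emph{Step 1: the polynomial.} Let $\tau=c/(m\sqrt L)$ with $c$ small, and let $\varphi_\tau$ be the $N(0,\tau^2I)$ density. As in \citet{KRV10}, we correct $p$ before smoothing it. Convolution with $\varphi_\tau$ acts on polynomials as $\exp(\tau^2\Delta/2)$, where $\Delta$ is the Laplacian. So the polynomial
$$v=\sum_{j\ge0}\frac{(-\tau^2\Delta/2)^jp}{j!}$$
satisfies $\varphi_\tau*v=p$. By \eqref{eq:markov}, $|v-p|\le2(e^{d\tau^2m^2/2}-1)\le1/4$ on $S$, so $3/4\le v\le9/4$ there. Taylor's formula and \eqref{eq:markov} now give
\begin{equation}\label{eq:growth}
 |v(x+z)-v(x)|\le\tfrac94\big(e^{m\|z\|_1}-1\big)\qquad(x\in S,\ z\in\R^d).
\end{equation}
In particular $0\le v\le3$ on $S^+=\{x+z:x\in S,\ \|z\|_1\le1/(4m)\}$.

Put $G_0=\varphi_\tau*(v\one_{S^+})$. Then $0\le G_0\le3$ and $\int G_0\le C$. For $x\in S$ and $Z$ standard normal in $\R^d$, \eqref{eq:growth} gives
$$|G_0(x)-p(x)|\le\tfrac94\,\E\big[e^{c\|Z\|_1};\ \|Z\|_1>\sqrt L/(4c)\big]\le\epsilon,$$
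by the Cauchy--Schwarz inequality, if $c$ is small enough.

Cover $S^+$ by $C\tau^{-d}$ cubes of side $\tau$. For complex $y$ with $|\operatorname{Im}y_i|\le\tau$ we have $|\varphi_\tau(x-y)|\le C\tau^{-d}\le e^{CL}$. Apply Lemma~\ref{lem:moment} on each cube with $J=\lceil CL\rceil$. We obtain a nonnegative combination $G$ of at most $C\tau^{-d}L^d\le Ck^{2d}L^{3d/2}$ translates of $\varphi_\tau$ such that
\begin{equation}\label{eq:G}
 0\le G\le4,\qquad\int G\le C,\qquad|G-p|\le2\epsilon\ \text{ on }S.
\end{equation}

\emph{Step 2: a half-line.} Let $\varphi$ be the standard normal density on $\R$. Put $b=C\sqrt L\ge2$, $U=2b/\epsilon$, and
$$\chi_0(t)=\frac1{Z_b}\int_1^U\varphi(ut-b)\frac{\ddr u}u,\qquad Z_b=\int_1^\infty\varphi(y-b)\frac{\ddr y}y\ge\frac1{3b}.$$
Choose the constant in $b$ so large that $3b\,\varphi(b-1)\log U\le\epsilon$. For $t\le0$ we have $\varphi(ut-b)\le\varphi(b-1)$, so $\chi_0(t)\le\epsilon$. For $t>0$,
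$$\chi_0(t)=\frac1{Z_b}\int_t^{Ut}\varphi(y-b)\frac{\ddr y}y.$$
The range $y<1$ contributes at most $\epsilon$, so $\chi_0(t)\le1+\epsilon$. If $\epsilon\le t\le1$, then $[t,Ut]\supset[1,2b]$, so $\chi_0(t)\ge1-3b\,\varphi(b)\ge1-\epsilon$.

To discretize, cover $[1,U]$ by $Cb\log U\le CL^{3/2}$ intervals of the form $|u-u_0|\le u_0/(8b)$. For complex $u$ with $|u-u_0|\le u_0/(4b)$ and real $t$, write $ut=y+iy'$. Then $|y'|\le|y|/(2b)$, whence $y'^2\le(y-b)^2+1/2$ and $|\varphi(ut-b)|\le1$. The mixing measure has total mass $Z_b^{-1}\log U\le CL^{3/2}$. Lemma~\ref{lem:moment} with $J=\lceil CL\rceil$ therefore gives a nonnegative combination $\chi$ of at most $CL^{5/2}$ functions $t\mapsto\varphi(ut-b)$ such that
\begin{equation}\label{eq:chi}
 0\le\chi\le1+2\epsilon,\qquad\chi\le2\epsilon\ \text{ on }(-\infty,0],\qquad|\chi-1|\le2\epsilon\ \text{ on }[\epsilon,1].
\end{equation}

\emph{Step 3: the product.} Let
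$$g'(x)=G(x)\prod_{i=0}^d\chi(\ell_i(x)).$$
On expanding the product, each term is a nonnegative constant times the exponential of a concave quadratic. The factor from $G$ makes this quadratic strictly concave, so the term is a multiple of a normal density. There are at most $Ck^{2d}L^{3d/2+5(d+1)/2}=Ck^{2d}L^{4d+5/2}$ terms.

We bound the error by \eqref{eq:G} and \eqref{eq:chi}. Outside $S$ some $\ell_i$ is negative, so $g'\le C\epsilon G$ there. Where all $\ell_i\ge\epsilon$ we have $|g'-p|\le C\epsilon$. The rest of $S$ has volume at most $C\epsilon$, and $g'$ and $p$ are bounded on it. Hence $\|g'-p\one_S\|_1\le C\epsilon$.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $q$ be a polynomial of degree at most $k$, $k\ge1$, whose oscillation on a simplex $S$ is at most $B\ge1$. Let $\epsilon\le e^{-2}$ and $L=\log(1/\epsilon)$. There is $g\in\PP_{N,k'}$ with $|g-e^q\one_S|\le\epsilon e^q\one_S$ almost everywhere, $N\le C(k^2B)^d$ and $k'\le CkL/\log L$.
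\end{lemma}

\begin{proof}
We may take $S$ standard. By \eqref{eq:markov}, $q$ is $Ck^2B$-Lipschitz on $S$. Intersecting $S$ with a grid and triangulating gives $C(k^2B)^d$ simplices, on each of which $q$ oscillates by at most $1/4$. On such a simplex fix a point $z$ and replace $e^q$ by $e^{q(z)}\sum_{i\le j}(q-q(z))^i/i!$. The relative error is at most $1/j!$, which is at most $\epsilon$ for some $j\le CL/\log L$. The result is a cell, because $e^{1/4}(1+\epsilon)/(1-\epsilon)\le2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:approx}(ii)]
By affine invariance it suffices to treat the standard normal density. It has mass at most $\epsilon/2$ outside the cube $[-C\sqrt L,C\sqrt L]^d$, and its logarithm oscillates by at most $CL$ on that cube. Triangulate the cube and apply Lemma~\ref{lem:exp} with $k=2$ and $\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:priors}]
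Condition (P1) is clear. Define $\Xi_T$ by restricting $\alpha$ to a fixed compact subset of $(0,\infty)$ of positive probability, and by imposing those of the following conditions that are relevant:
\begin{itemize}
\item $\|m\|\le1$, and the eigenvalues of $B$ lie in $[T^2,2T^2]$;
\item the eigenvalues of $\Psi$, and the rate $b$, lie in $[1/T,2/T]$;
\item $\kappa\in[T^{-3},2T^{-3}]$ and $\tau^2\in[T,2T]$.
\end{itemize}
Each has probability at least $T^{-C}$, because the exponential factor in the corresponding hyperprior density is bounded below on the set in question.

In cases (i) and (ii), for $\xi\in\Xi_T$, the density of $(\mu,\Sigma^{-1})$ is at least $T^{-C}$ wherever $\|\mu\|\le T+1$ and the eigenvalues of $\Sigma^{-1}$ lie in $[1/T,T+1]$. Again this is because its exponential factors are bounded below. For $\theta\in\Theta_T$, this region contains a subset of $B_T(\theta)$ of Lebesgue measure at least $T^{-C}$, which proves (P2).

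In case (iii), represent the covariance matrix of $\theta\in\Theta_T$ by its spectral decomposition. In case (iv), write it as $\Gamma\Gamma^T+\lambda_d(\Sigma)I$ with $\|\Gamma\|_2\le\sqrt T$. Changing $O$, $\Gamma$ and the diagonal of $\Omega^{-1}$ by at most $T^{-C}$ changes $\Sigma^{-1}$ by at most $1/T$. For $\xi\in\Xi_T$, such a neighborhood has probability at least $T^{-C'}$ by the same density bounds.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:line}]
Suppose $\sigma_{N,k}(\sqrt{f_0})\lessapprox N^{-s}$, and let $q$ be a corresponding approximation. Then $h(f_0,q^2)\le\|\sqrt{f_0}-q\|_2$. Cut each interval $I$ of $q$ at the zeros of $q$ and $q'$, and at the points where $q^2$ crosses one of the levels $2^{-j}\max_Iq^2$, $j\le\lceil2s\log_2N\rceil$. Discard the parts where $q^2$ is below the lowest level. Since $|I|\max_Iq^2\le(k+1)^2\int_Iq^2$, the discarded mass is at most $CN^{-2s}$. What remains is a sum of $CN\log N$ cells of degree $2k$. This proves statement (iii) of Theorem~\ref{th:main}(b).

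Conversely, assume (iii), and take $g_j\in\PP_{2^j,j}$ with $h(f_0,g_j)\le Cj^C2^{-js}$. The support of $g_j$ splits into at most $2^{j+1}$ intervals, on each of which $g_j$ is a constant times $1+y$, for a polynomial $y$ with $|y|\le1/3$. Truncating the binomial series of $\sqrt{1+y}$ after $Cj$ terms gives a piecewise polynomial $v_j$ of degree at most $Cj^2$ with $\|\sqrt{f_0}-v_j\|_2\le Cj^C2^{-js}$.

Let $v_0=0$ and $w_j=v_j-v_{j-1}$. Then $w_j$ has at most $C2^j$ pieces and $\|w_j\|_2\le Cj^C2^{-js}$. For $j\le J$, cut each piece into $2^{J-j}$ equal intervals, and on each of these project $w_j$ on the polynomials of degree $k$. We use the $L_2$ form of Markov's inequality, $\|w'\|_{L_2(I)}\le C(\deg w)^2|I|^{-1}\|w\|_{L_2(I)}$. It shows that the error is at most $C(j^42^{j-J})^{k+1}\|w_j\|_2$, which is at most $CJ^C2^{-Js}$ because $k+1\ge s$. The sum of the projections over $j\le J$ has degree $k$, has at most $CJ2^J$ pieces, and lies within $CJ^C2^{-Js}$ of $\sqrt{f_0}$.
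\end{proof}

For Proposition~\ref{pr:concave} we cover a convex body by Macbeath regions, in the manner of \citet{BL88}, and then subdivide adaptively as in \citet{BS67}. The covering argument is classical, and we give it in the form we need.

\begin{lemma}\label{lem:cover}
Let $K$ be a convex body of volume one and let $m\ge8$. There are parallelepipeds $Q_1,Q_2,\dots$, finite in number, with the following properties.
\begin{itemize}
\item[(a)] The dilate of $Q_j$ by the factor $d+1$ about its center lies in $K$.
\item[(b)] Each $Q_j$ meets at most $C$ others, and $\vol(K\setminus\bigcup_jQ_j)\le Cm^{-2/(d+1)}$.
\item[(c)] All volumes are at least $c/m$, and for each $w>0$ at most $Cw^{-(d-1)/(d+1)}$ of them lie in $[w,2w]$.
\end{itemize}
\end{lemma}

\begin{proof}
For $x\in K$ let $B(x)=(K-x)\cap(x-K)$ and $u(x)=\vol B(x)=(\one_K*\one_K)(2x)$. We first show that
\begin{equation}\label{eq:wet}
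 \vol\{x\in K:u(x)\le t\}\le Ct^{2/(d+1)}.
\end{equation}
Let $K^\circ$ be the centered ball of volume one and $u^\circ$ its function. Riesz's rearrangement inequality, applied to the set $\{u>t\}$, gives $\int(u-t)_+\le\int(u^\circ-t)_+$. Since $\int u=\int u^\circ=2^{-d}$, it follows that $\int_K(t-u)_+\le\int_{K^\circ}(t-u^\circ)_+$. At distance $z$ from the boundary of the ball, $u^\circ\ge cz^{(d+1)/2}$. So the last integral is at most $Ct^{1+2/(d+1)}$, and using this bound at $2t$ gives \eqref{eq:wet}.

Next, if $y\in x+\eta B(x)$ with $0<\eta<1$, then
\begin{equation}\label{eq:compare}
 (1-\eta)B(x)\subset B(y)\subset(1+\eta)B(x).
\end{equation}
The first inclusion holds because $y+(1-\eta)B(x)\subset x+B(x)\subset K$. For the second, let $z\in B(y)$. The points $x\pm z/(1+\eta)$ are convex combinations of $y\pm z\in K$ and $x-(y-x)/\eta\in K$.

Let $\eta=1/\{6d(d+1)\}$. Choose a maximal family of points $x_j$ with $u(x_j)\ge1/m$ such that the sets $x_j+\eta B(x_j)$ are disjoint. If $u(y)\ge1/m$, then $y+\eta B(y)$ meets one of these sets. Applying \eqref{eq:compare} at a common point gives $B(y)\subset2B(x_j)$, and so $y\in x_j+3\eta B(x_j)$. By Auerbach's lemma there is a parallelepiped $Q_j$ centered at $x_j$ with
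$$x_j+3\eta B(x_j)\subset Q_j\subset x_j+3d\eta B(x_j).$$
Property (a) follows from the choice of $\eta$, and the volume bound in (b) follows from \eqref{eq:wet}.

If $Q_i$ meets $Q_j$, then \eqref{eq:compare} gives $B(x_j)/3\subset B(x_i)\subset3B(x_j)$. The disjoint sets $x_i+\eta B(x_i)$ then lie in $x_j+3B(x_j)$ and have volume at least $(\eta/3)^du(x_j)$, so their number is bounded. Finally, $\vol Q_j$ is comparable to $u(x_j)$. The sets $x_j+\eta B(x_j)$ with $\vol Q_j\in[w,2w]$ are disjoint, have volume at least $cw$, and lie in $\{u\le Cw\}$. Thus \eqref{eq:wet} gives (c).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:concave}]
Let $\zeta=1/5$ if $d=1$, and $\zeta=(d-1)/(d+1)$ if $d\ge2$. We first prove that, for all $m\ge8$ and all log-concave densities $f=e^{-V}$,
\begin{equation}\label{eq:lc}
 \delta_N^2(f)\le Cm^{\zeta-1}(\log m)^C\quad\text{for some }N\le Cm^\zeta(\log m)^C.
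\end{equation}

\emph{Step 1: truncation.} Take $V$ lower semicontinuous, and let $A_t=\{V\le\min V+t\}$. By convexity, $\vol A_t\le t^d\vol A_1$ for $t\ge1$. Also $\|f\|_\infty\vol A_1\le e$. Let $L=\log m$ and $K=A_L$. Since $\delta_N$ is affine invariant, we may assume $\vol K=1$. Then
$$\|f\|_\infty\le eL^d,\qquad\int_{K^c}f\le e\int_L^\infty t^de^{-t}\,\ddr t\le CL^d/m.$$

\emph{Step 2: subdivision.} Fix a parallelepiped $Q_j$ from Lemma~\ref{lem:cover}, of volume $w$, and use affine coordinates in which it is $[-1,1]^d$. The oscillation of $V$ on $[-d-1,d+1]^d$ is at most $L$. Hence its one-sided partial derivatives on $[-d,d]^d$ are bounded by $L$. For a dyadic subcube $R$ with center $z$ and half-side $r$, put
$$\omega(R)=\sum_{i=1}^d\{V(z+dre_i)+V(z-dre_i)-2V(z)\},$$
where $e_i$ are the coordinate vectors. Let $\ell_R$ be a supporting affine function of $V$ at $z$. The cube $R$ lies in the convex hull of the points $z\pm dre_i$, and $V-\ell_R$ is convex and nonnegative. So $0\le V-\ell_R\le\omega(R)$ on $R$. Moreover,
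\begin{equation}\label{eq:omega}
 \omega(R)\le CLr,\qquad\sum_{R\text{ of half-side }r}\omega(R)\le CLr^{2-d}.
\end{equation}
For the second bound, note that the $i$th term of $\omega(R)$ is at most $dr$ times the increase of $\partial_iV$ along the segment joining $z\pm dre_i$. These segments lie on $r^{1-d}$ lines, and their interiors overlap at most $d$ times. The total increase along each line is at most $2L$.

Starting from $Q_j$, split a cube $R$ into its $2^d$ children whenever $wr^d\omega(R)^2>L^2/m$. Here $wr^d$ is the volume of $R$ in the coordinates of Step 1. Put $y=wm$, so that $c\le y\le m$. By \eqref{eq:omega}, no cube of half-side $r$ is split unless $yr^{d+2}\ge c$, and the number that are split is at most
$$C\min\{r^{-d},\ y^{1/2}r^{2-d/2}\}.$$
For $d\le4$, a weighted geometric mean of the two terms bounds this by $Cy^{d/(d+4)}$. For $d>4$, the lower bound on $r$ gives $Cy^{(d-1)/(d+2)}$. Both exponents are at most $\zeta$, and splitting occurs at no more than $CL$ levels. So $Q_j$ ends up divided into at most $CL(wm)^\zeta$ cubes. Summing over dyadic ranges of $w\in[c/m,1]$ and using Lemma~\ref{lem:cover}(c), the total number of final cubes is $N_0\le CL^2m^\zeta$.

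\emph{Step 3: the approximation.} For each final cube $R$ of $Q_j$, set $g=e^{-\ell_R-\omega(R)}$ on $R\setminus\bigcup_{i<j}Q_i$. Set $g=0$ outside $\bigcup_jQ_j$. On the piece corresponding to $R$ we have $(\sqrt f-\sqrt g)^2\le f\omega(R)^2/4$. Therefore
$$h^2(f,g)\le\frac{CL^d}m+CL^d\Big\{m^{-2/(d+1)}+\frac{N_0L^2}m\Big\}\le CL^{d+4}m^{\zeta-1}.$$
By Lemma~\ref{lem:cover}(b), each piece is a union of at most $C$ simplices, and $\ell_R$ oscillates by at most $CL$ on each. Lemma~\ref{lem:exp} and Theorem~\ref{th:approx}(i), with $\epsilon=1/m$, now give \eqref{eq:lc}.

\emph{Step 4: heavy tails.} Let $f=V^{-\nu}$ with $V$ lower semicontinuous. Integrability of $f$ forces the sublevel sets of $V$ to be bounded and, since $\nu>d$, forces $\min V>0$. By rescaling $x$ we may assume $\min V=1$. Then $\vol\{V\le2\}\le2^\nu$, and convexity gives $\vol\{V\le y\}\le2^\nu y^d$ for $y\ge1$. Hence $\int e^{-tV}\le Ct^{-d}e^{-t/2}$ for $t>0$.

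Let $\eta=1/\log n$ and $t_j=e^{j\eta}$. By Poisson summation and the bound $|\Gamma(\nu+iy)|\le Ce^{-|y|}$, we have, uniformly in $v>0$,
$$\eta\sum_{j\in\mathbb Z}(t_jv)^\nu e^{-t_jv}=\sum_{l\in\mathbb Z}\Gamma(\nu+2\pi il/\eta)\,v^{-2\pi il/\eta}=\Gamma(\nu)\{1+O(1/n)\}.$$
So $f=\{1+O(1/n)\}\,\eta\,\Gamma(\nu)^{-1}\sum_jt_j^\nu e^{-t_jV}$. The terms with $t_j\notin[n^{-1/(\nu-d)},n]$ have total integral $O(1/n)$. Thus $f$ is within $C/n$ in $L_1$ of a nonnegative combination of $C\log^2n$ log-concave densities.

Finally, let $f_0$ be a mixture of $J\le n/8$ members of $\mathcal C_\nu$; for larger $J$ there is nothing to prove. Apply \eqref{eq:lc} with $m=n/J$ to each of the resulting $CJ\log^2n$ log-concave densities. The subadditivity of $h^2$ gives $r_n^2\lessapprox(J/n)^{1-\zeta}$, and Theorem~\ref{th:oracle} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:jump}]
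Choose dyadic numbers $r_2\le r_1$, with $r_1$ comparable to $n^{-1/(2\beta+d)}$ and $r_2$ comparable to $\min\{r_1,n^{-1/(\kappa+d-1)}\}$. Start from the grid of side $r_1$, and subdivide the cubes meeting the boundary of $\Omega$ until their side is $r_2$. This gives $N\le C(r_1^{-d}+r_2^{1-d})$ cubes. On each cube replace $u_1,u_2$ by their Taylor polynomials, and on each boundary cube replace $\Omega$ by a half-space. The squared Hellinger error is at most $C(r_1^{2\beta}+r_2^\kappa)$. By Lemma~\ref{lem:exp}, the result is within $C/n$ in $L_1$ of $\PP_{CN,C\log n}$. Now apply Theorem~\ref{th:main}(a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:barron}]
By \citet{SX24}, for each $f_0\in\mathcal N_B$ and $N\ge1$ there is $g=\sum_{j\le N}c_j\sigma_j$, with $\sigma_j(x)=(w_j^Tx+b_j)_+$ and $\|w_j\|=1$, such that
$$\sum_j|c_j|\le C,\qquad\|f_0-g\|_{L_2([0,1]^d)}\le CN^{-(d+3)/(2d)}.$$
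Both $f_0$ and $g$ are $C$-Lipschitz, so $g\ge1/(2B)$ on the cube once $N\ge C$. We must dispose of the negative coefficients. Cut $[0,1]^d$ into cubes of diameter at most $r$, where $r$ is a constant with $3r\sum_j|c_j|<1/(2B)$. On such a cube, with center $z$,
$$g(x)=\Big\{g(z)-3r\sum_j|c_j|\Big\}+\sum_j|c_j|\Big\{3r+\operatorname{sign}(c_j)\big(\sigma_j(x)-\sigma_j(z)\big)\Big\}.$$
The first bracket is a positive constant. Each of the others takes values in $[2r,4r]$ and is affine on either side of a hyperplane. Hence $g\one_{[0,1]^d}\in\PP_{CN,1}$. Since $f_0\ge1/B$, it follows that $e_{CN,1}(f_0)\le CN^{-(d+3)/(2d)}$. Apply Theorem~\ref{th:main}(a) with $N=\lceil n^{d/(2d+3)}\rceil$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lower}]
We use repeatedly that $|\sqrt{G(A)}-\sqrt{F_0(A)}|\le h(f_0,g)$ for every set $A$, where $G$ is the measure with density $g$.

(i) The upper bound follows from Proposition~\ref{pr:concave}, whose proof also gives $H_n\lessapprox n^{(d-1)/(d+1)}$. We claim that
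\begin{equation}\label{eq:ball}
 e_{N,k}(f_0)\ge cN^{-1/(d-1)}\quad\text{for all }N,k.
\end{equation}
Given this, Theorem~\ref{th:approx}(ii) with $\epsilon=1/n$ yields $\delta_{H_n}(f_0)\ge c(H_n\log^dn)^{-1/(d-1)}-Cn^{-1/2}$, and Theorem~\ref{th:oracle} gives the lower bound.

To prove \eqref{eq:ball}, let $g=\sum_{j\le N}p_j\one_{S_j}\in\PP_{N,k}$ and $\eta=h(f_0,g)$. Let $K$ be the unit ball, so that $G(K^c)\le\eta^2$. Put $t=cN^{-2/(d-1)}$. Let $A$ be the shell $\{1-t\le\|x\|\le1\}$ minus the balls of radius $2d\sqrt t$ around the vertices of all the $S_j$. Each ball removes a volume of at most $Ct^{(d+1)/2}$, so $F_0(A)\ge c't$ if $c$ is small.

Let $x\in A\cap S_j$. Some vertex $v$ of $S_j$ has barycentric weight at least $1/(d+1)$ at $x$, and then both points $x\pm(v-x)/d$ lie in $S_j$. One of them has squared norm at least $(1-t)^2+4t>1$. The maps $x\mapsto x\pm(v-x)/d$ are homotheties of ratio at least $1/2$. Hence $\vol(A\cap S_j)\le C\vol(S_j\setminus K)$. As $\max p_j\le2\min p_j$ on $S_j$, we get $G(A)\le CG(K^c)\le C\eta^2$. Therefore $\sqrt{c't}\le\sqrt{G(A)}+\eta\le C\eta$, which is \eqref{eq:ball}.

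(ii) The first claim follows from Theorem~\ref{th:main}(a), since $f_0\in\PP_{d!,1}$. For a location mixture, condition on $\Sigma$, on any hyperparameters and on the latent locations $\mu_1,\dots,\mu_n$. The mixing measure is then a DP with parameter $\alpha P^*+\sum_i\delta_{\mu_i}$, so its expected mass outside these locations is at most $\alpha/n$. With posterior probability at least $1-\alpha n^{-1/4}$, the density $f$ is therefore within Hellinger distance $n^{-3/8}$ of some
$$g=\sum_{j\le n}w_j\phi_{(\mu_j,\Sigma)},\qquad\sum_jw_j\le1.$$
Since $1/(2d)<3/8$, it suffices to show that $\eta=h(f_0,g)\ge cn^{-1/(2d)}(\log n)^{-1/4}$ for every such $g$. We may assume $\eta\le1/4$.

Let $\sigma^2=\Sigma_{ii}$ be the largest diagonal entry of $\Sigma$. Let $A$ be the union of the balls of radius $4\sqrt d\,\sigma$ around the $\mu_j$. Chebyshev's inequality gives $G(A^c)\le1/16$, so $F_0(A^c)\le1/4$. Thus $\vol A\ge3/4$, and $\sigma\ge cn^{-1/d}$.

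Put $b=2\sqrt{\log n}$, $t=\min(\sigma/b,1)$ and $A_\pm=\{x:0<\pm x_i<t\}$. A component whose $i$th mean coordinate is at most $2b\sigma$ gives $A_+$ at most $e^4$ times the mass it gives $A_-$. Any other component gives $A_+$ mass at most $n^{-2}$. As $F_0(A_-)=0$, we have $G(A_-)\le\eta^2$, and so
$$\sqrt t=\sqrt{F_0(A_+)}\le\sqrt{G(A_+)}+\eta\le(e^2+1)\eta+1/n.$$
Since $t\ge cn^{-1/d}/\sqrt{\log n}$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[B\'ar\'any and Larman(1988)]{BL88}
B\'ar\'any, I. and Larman, D. G. (1988). Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika} 35.

\bibitem[Berenfeld et al.(2024)]{BRR24}
Berenfeld, C., Rosa, P. and Rousseau, J. (2024). Estimating a density near an unknown manifold: a Bayesian nonparametric approach. \emph{Ann. Statist.} 52.

\bibitem[Birman and Solomyak(1967)]{BS67}
Birman, M. S. and Solomyak, M. Z. (1967). Piecewise-polynomial approximations of functions of the classes $W_p^\alpha$. \emph{Mat. Sb.} 73.

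\bibitem[Boucheron et al.(2005)]{BBL05}
Boucheron, S., Bousquet, O. and Lugosi, G. (2005). Theory of classification: a survey of some recent advances. \emph{ESAIM Probab. Stat.} 9.

\bibitem[Canale and De Blasi(2017)]{CDB17}
Canale, A. and De Blasi, P. (2017). Posterior asymptotics of nonparametric location-scale mixtures for multivariate density estimation. \emph{Bernoulli} 23. arXiv:1306.2671.

\bibitem[Chan et al.(2014)]{CDSS14}
Chan, S.-O., Diakonikolas, I., Servedio, R. A. and Sun, X. (2014). Efficient density estimation via piecewise polynomial approximation. \emph{Proc. STOC}.

\bibitem[Compton and Li(2026)]{CL26}
Compton, S. and Li, J. (2026). Density estimation for Hellinger via minimum-distance estimators: mixtures of Gaussians, log-concave, and more. arXiv:2606.11469.

\bibitem[DeVore and Lorentz(1993)]{DL93}
DeVore, R. A. and Lorentz, G. G. (1993). \emph{Constructive Approximation}. Springer.

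\bibitem[Erb et al.(2019)]{EHR19}
Erb, W., Hangelbroek, T. and Ron, A. (2019). Anisotropic Gaussian approximation in $L_2(\R^2)$. arXiv:1910.10319.

\bibitem[Escobar and West(1995)]{EW95}
Escobar, M. D. and West, M. (1995). Bayesian density estimation and inference using mixtures. \emph{J. Amer. Statist. Assoc.} 90.

\bibitem[Ferguson(1973)]{Fer73}
Ferguson, T. S. (1973). A Bayesian analysis of some nonparametric problems. \emph{Ann. Statist.} 1.

\bibitem[Ghosal et al.(2000)]{GGV00}
Ghosal, S., Ghosh, J. K. and van der Vaart, A. W. (2000). Convergence rates of posterior distributions. \emph{Ann. Statist.} 28.

\bibitem[Ghosal and van der Vaart(2001)]{GV01}
Ghosal, S. and van der Vaart, A. W. (2001). Entropies and rates of convergence for maximum likelihood and Bayes estimation for mixtures of normal densities. \emph{Ann. Statist.} 29.

\bibitem[Han(2021)]{Han21}
Han, Q. (2021). Set structured global empirical risk minimizers are rate optimal in general dimensions. \emph{Ann. Statist.} 49.

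\bibitem[Hangelbroek and Ron(2010)]{HR10}
Hangelbroek, T. and Ron, A. (2010). Nonlinear approximation using Gaussian kernels. \emph{J. Funct. Anal.} 259.

\bibitem[Kerkyacharian and Picard(2000)]{KP00}
Kerkyacharian, G. and Picard, D. (2000). Thresholding algorithms, maxisets and well-concentrated bases. \emph{Test} 9.

\bibitem[Kim and Samworth(2016)]{KS16}
Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. \emph{Ann. Statist.} 44.

\bibitem[Korostelev and Tsybakov(1993)]{KT93}
Korostelev, A. P. and Tsybakov, A. B. (1993). \emph{Minimax Theory of Image Reconstruction}. Springer.

\bibitem[Kruijer et al.(2010)]{KRV10}
Kruijer, W., Rousseau, J. and van der Vaart, A. W. (2010). Adaptive Bayesian density estimation with location-scale mixtures. \emph{Electron. J. Stat.} 4.

\bibitem[Kur et al.(2019)]{KDR19}
Kur, G., Dagan, Y. and Rakhlin, A. (2019). Optimality of maximum likelihood for log-concave density estimation and bounded convex regression. arXiv:1903.05315.

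\bibitem[Lecestre(2023)]{Lec23}
Lecestre, A. (2023). Robust estimation in finite mixture models. \emph{ESAIM Probab. Stat.} 27.

\bibitem[Li et al.(2022)]{LLM22}
Li, J., Liu, A. and Moitra, A. (2022). Robust model selection and nearly-proper learning for GMMs. \emph{Proc. NeurIPS}. arXiv:2106.02774.

\bibitem[Lo(1984)]{Lo84}
Lo, A. Y. (1984). On a class of Bayesian nonparametric estimates: I. Density estimates. \emph{Ann. Statist.} 12.

\bibitem[Mariucci et al.(2020)]{MRS20}
Mariucci, E., Ray, K. and Szab\'o, B. (2020). A Bayesian nonparametric approach to log-concave density estimation. \emph{Bernoulli} 26.

\bibitem[M\"uller et al.(1996)]{MEW96}
M\"uller, P., Erkanli, A. and West, M. (1996). Bayesian curve fitting using multivariate normal mixtures. \emph{Biometrika} 83.

\bibitem[Naulet and Rousseau(2017)]{NR17}
Naulet, Z. and Rousseau, J. (2017). Posterior concentration rates for mixtures of normals in random design regression. \emph{Electron. J. Stat.} 11.

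\bibitem[Shen et al.(2013)]{STG13}
Shen, W., Tokdar, S. T. and Ghosal, S. (2013). Adaptive Bayesian multivariate density estimation with Dirichlet mixtures. \emph{Biometrika} 100.

\bibitem[Siegel and Xu(2024)]{SX24}
Siegel, J. W. and Xu, J. (2024). Sharp bounds on the approximation rates, metric entropy, and $n$-widths of shallow neural networks. \emph{Found. Comput. Math.} 24.

\bibitem[Wilhelmsen(1974)]{Wil74}
Wilhelmsen, D. R. (1974). A Markov inequality in several dimensions. \emph{J. Approx. Theory} 11.

\bibitem[Yang and Barron(1999)]{YB99}
Yang, Y. and Barron, A. (1999). Information-theoretic determination of minimax rates of convergence. \emph{Ann. Statist.} 27.

\end{thebibliography}

\end{document}
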